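\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\sym}{sym}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\Lc}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ot}{\widetilde{\mathcal O}}
\newcommand{\Oh}{\mathcal O}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\av}[1]{\mathrm{av}[#1]}

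\title{The Maximum-Volume Inscribed Ellipsoid\\ in Matrix Multiplication Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the maximum-volume inscribed ellipsoid (MaxIE) of a polytope can be computed to high accuracy in matrix multiplication time. Suppose the polytope has $m$ facets and lies between concentric balls with radius ratio $R$. Our deterministic algorithm finds an inscribed ellipsoid with at least $e^{-\epsilon}$ times the maximum volume in $m^\omega\,\mathrm{polylog}(mR/\epsilon)$ arithmetic operations. The bound holds for every admissible matrix multiplication exponent $\omega\ge2$. It therefore replaces the $m^{3.5}$ of Khachiyan--Todd, Nemirovski and Anstreicher by $m^3$ in classical arithmetic, and by $m^{9/4+o(1)}$ with current fast multiplication. The algorithm is a primal--dual method with polylogarithmically many phases. Each phase inverts one Newton matrix and then integrates a nonlinear flow, which turns the Newton direction into a direction that admits a long step. The same bound, without $R$, holds for the minimum-volume covering ellipsoid. A smaller exponent for MaxIE would give a faster method for multiplying $0$--$1$ matrices.
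\end{abstract}

\section{Introduction}
The maximum-volume inscribed ellipsoid (MaxIE), or John ellipsoid, is the standard affine normalization of a polytope in cutting-plane methods, integer programming and sampling. We consider
\begin{equation}\label{eq:P}
P=\{x\in\R^n: a_i^\top x\le1,\ i\in[m]\},\qquad \bar B_2(0,1)\subseteq P\subseteq\bar B_2(0,R).
\end{equation}
Given $\gamma\in(0,1)$, the task is to find a \emph{$\gamma$-maximal} ellipsoid, that is, an ellipsoid in $P$ whose volume is at least $\gamma$ times the largest possible. We put $\epsilon:=\min\{1,\log(1/\gamma)\}$.

Since the work of Khachiyan and Todd \cite{KT} in 1993, the best high-accuracy bound in terms of $m$ has had the exponent $3.5$. It comes from about $\sqrt m$ Newton steps, each on a dense system of order about $m$. Sun \cite{Sun} recently analyzed the polarity process, which approaches MaxIE through a sequence of minimum-volume covering ellipsoid (MinCE) problems. He obtained instance-dependent estimates and pointed out that they do not improve the worst-case bound. In this paper we remove the factor $\sqrt m$. Up to logarithmic factors, the whole problem costs as much as one Newton step.

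The outer loop is Algorithm~\ref{alg:outer}. Like the polarity process, it works with the points $\tilde a_i(x)=a_i/(1-a_i^\top x)$, whose convex hull is the shifted polar $(P-x)^\circ$. Its subproblem \eqref{eq:S} and its parameters are specified in Sections~\ref{sec:prelim} and~\ref{sec:outer}.

\begin{algorithm}[h]
\caption{The Outer Process}\label{alg:outer}
\begin{algorithmic}[1]
\State \textbf{Initialize:} $x_0=0$, $B_0=I$;
\For{$k=0,1,\ldots,32\Lambda^2-1$}
\State find a feasible $(B,y)$ for \eqref{eq:S} at $x_k$ within $\epsilon_{\rm sub}$ of optimal; \Comment{Section~\ref{sec:ipm}}
\State $x_{k+1}\gets x_k+y/2$, $B_{k+1}\gets B$;
\EndFor
\State \Return the last ellipsoid $\E(x_{k+1},B_{k+1})$.
\end{algorithmic}
\end{algorithm}

\subsection{Related work}
The barrier framework of Nesterov and Nemirovskii \cite{NN} gives the exponent $4.5$ for MaxIE. Khachiyan and Todd \cite{KT} lowered it to $3.5$. Nemirovski \cite{Nem} and Anstreicher \cite{Ans} removed a logarithmic factor and reached $\Oh(m^{3.5}\log(mR/\epsilon))$. Even if each Newton step of these methods is charged only $\Oh(m^\omega)$, the total is of order $m^{\omega+1/2}$. For MinCE, Khachiyan \cite{Kh} proved a bound with the exponent $3.5$ and no dependence on $R$.

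Leverage-score methods \cite{CCLY,WY} treat centrally symmetric polytopes and have a cost polynomial in $1/\epsilon$. The high-accuracy variants in \cite{Li} involve instance-dependent constants. Cutting-plane methods \cite{JLSW} need about $n^2$ iterations with a total cost of at least order $n^6$, and they are the better choice only for very tall instances.

For linear programming, lazy updating goes back to Karmarkar \cite{Kar}. It led to the bounds of Cohen, Lee and Song \cite{CLS} and van den Brand \cite{vdB}, which are $m^\omega$ plus secondary terms. A recent randomized algorithm \cite{LP} removes those terms, using a matrix inverse to set up a nonlinear fixed-point equation. This is the closest work in spirit, and we claim no new bound for linear programs. The difficulty specific to MaxIE is the shape matrix: its change must be controlled in operator norm, and it interacts with all constraints at once. For general semidefinite programs, the fastest methods \cite{SZ} still take a polynomial number of Newton steps.

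Several of our ingredients are classical. The outer process is a trust-region version of the linearization in \cite{KT}. The scalar part of our flow can be viewed as a continuous-time Douglas--Rachford splitting \cite{LM} with exponential multipliers \cite{TB}. Driving exponential weights by single matrix columns is the idea of Grigoriadis and Khachiyan \cite{GK}. We also use the Golden--Thompson inequality as in \cite{AW}, and derandomization by pessimistic estimators \cite{Rag}.

\subsection{Our contributions}
\begin{itemize}
\item \textbf{MaxIE in matrix multiplication time.} We compute a $\gamma$-maximal ellipsoid deterministically in
\[
m^{\omega}\bigl(\log(mR/\epsilon)\bigr)^{\Oh(1)}
\]
arithmetic operations (Theorem~\ref{thm:main}). There are no instance-dependent constants and no secondary terms, whatever the value of $\omega$. By \cite{OAI}, any $\omega>9/4$ is admissible.

\item \textbf{Long steps from one inversion.} Newton directions guarantee only steps of length about $1/\sqrt m$. At essentially the same cost, we construct directions that admit steps of inverse polylogarithmic length (Theorem~\ref{thm:dir}). We split the shape matrix into blocks so that the blocks that can change quickly are narrow, and we let the blocks communicate with the Newton system through sparse updates only.

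\item \textbf{MinCE and optimality.} MinCE can be solved within the same bound, with no dependence on $R$ (Corollary~\ref{cor:mince}). An algorithm for MaxIE with exponent $\beta$ multiplies $0$--$1$ matrices with exponent $\beta$ (Proposition~\ref{prop:lower}).
\end{itemize}
The improvement is in the power of $m$. The power of the logarithm is large, whereas it is one in \cite{Nem,Ans}, and we do not claim that the method is practical.

\subsection{Notation and organization}
We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$ for the operator, Frobenius and nuclear norms, and $\sym A=(A+A^\top)/2$. Products (denoted by $\circ$), quotients, functions and inequalities of vectors are entrywise. For a positive vector $w$, let $\ip uv_w=\sum_iw_iu_iv_i$ and $\|u\|_w^2=\ip uu_w$.

Section~\ref{sec:prelim} fixes the model and Section~\ref{sec:outer} analyzes the outer process. Section~\ref{sec:dir} constructs the search directions. Section~\ref{sec:ipm} uses them to solve the subproblems and derives the overall bound.

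\section{Preliminaries}\label{sec:prelim}
\subsection{Model of computation}
We count real arithmetic operations, square roots and comparisons. Let $\omega\in[2,3]$ be any number such that two $k\times k$ matrices can be multiplied in $\Oh(k^\omega)$ operations. Fix an integer $\Lambda=\Oh(\log(mR/\epsilon))$ that exceeds both $\log(mR/\epsilon)$ and a large absolute constant. We use inequalities such as $\Oh(\Lambda)\le\Lambda^2/100$ without comment, and $\Ot$ hides factors $\Lambda^{\Oh(1)}$.

A positive definite matrix of order $k$ can be inverted and factored in $\Ot(k^\omega)$ operations. Until Section~\ref{sec:precision}, we also treat $\exp$ and $\log$ as unit-cost operations and charge $\Ot(k^\omega)$ for an exact symmetric diagonalization. That section removes these two conventions.

\subsection{Ellipsoids and the log-determinant divergence}
For $B\succ0$, let $\E(x,B)=\{x+B^{1/2}u:\|u\|\le1\}$. Its volume is proportional to $(\det B)^{1/2}$, and it lies in $P$ exactly when $x\in\operatorname{int}P$ and $\tilde a_i(x)^\top B\tilde a_i(x)\le1$ for all $i$. For $Y\succ0$ of order $n$, define the convex function
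\[
D(Y):=\tr Y-\log\det Y-n\ge0 .
\]

\begin{lemma}\label{lem:div}
Let $Y\succ0$, and let $S,Z$ be symmetric.
\begin{enumerate}
\item $\|Y-I\|_F^2\le2\max\{1,\|Y\|\}\,D(Y)$.
\item If $Y\succeq e^{-L}I$ with $L\ge1$ and $Y-I=S+Z$, then $D(Y)\le8L(\|S\|_F^2+\|Z\|_*)$.
\item If $\|S\|\le1/2$, then $-\log\det(I+S)\le-\tr S+\|S\|_F^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts 1 and 3 follow from the scalar inequalities
\begin{equation}\label{eq:scalar}
y-1-\log y\ge\frac{(y-1)^2}{2\max\{1,y\}}\quad(y>0),\qquad y-1-\log y\le(y-1)^2\quad(y\ge\tfrac12).
\end{equation}
For part 2, let $h(s)=\max_{|g|\le1}(gs-g^2/2)$. Checking the ranges $[e^{-L},\frac12]$, $[\frac12,2]$ and $[2,\infty)$ shows that $y-1-\log y\le8L\,h(y-1)$. Moreover,
\[
\tr h(S+Z)=\max_{G=G^\top,\ \|G\|\le1}\bigl(\ip G{S+Z}-\tfrac12\|G\|_F^2\bigr)\le\tfrac12\|S\|_F^2+\|Z\|_*.\qedhere
\]
\end{proof}

\section{Convergence of the outer process}\label{sec:outer}
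Let $F(x)$ be the maximum of $\log\det B$ over $\E(x,B)\subseteq P$, and let $x^*$ maximize $F$. Set $\alpha=1/(8\Lambda)$ and $\epsilon_{\rm sub}=\alpha\epsilon/2$. With $\tilde a_i=\tilde a_i(x)$, the subproblem at $x$ is
\begin{equation}\label{eq:S}
\begin{aligned}
\opt(x):=\max_{B\succ0,\ \|y\|_\infty\le2R}\quad&\log\det B\\
\text{s.t.}\quad&\tilde a_i^\top B\tilde a_i+\tilde a_i^\top y\le1,\quad \tilde a_i^\top B\tilde a_i\le3,\quad \tilde a_i^\top y\le\alpha,\quad i\in[m].
\end{aligned}
\end{equation}
The first family of constraints is that of \cite{KT}. The other two form a trust region, which will bound the multipliers in Section~\ref{sec:ipm}.

\begin{lemma}\label{lem:outer}
Suppose $1-a_i^\top x\ge e^{-4\Lambda}$ for all $i$.
\begin{enumerate}
\item If $(B,y)$ is feasible for \eqref{eq:S} and $x^+=x+y/2$, then $\E(x^+,B)\subseteq P$ and $1-a_i^\top x^+\ge e^{-\alpha}(1-a_i^\top x)$.
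\item $\opt(x)\ge(1-\alpha/2)F(x)+(\alpha/2)F(x^*)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The ratio of the new slack to the old one is $1-\tilde a_i^\top y/2\ge1-\alpha/2\ge e^{-\alpha}$. Since $\tilde a_i^\top B\tilde a_i\le1-\tilde a_i^\top y\le(1-\tilde a_i^\top y/2)^2$, part 1 follows.

For part 2, write the optimal matrices at $x$ and $x^*$ as $CC^\top$ and $C\Diag(b)C^\top$. Take $B=C\Diag(b^{\alpha/2})C^\top$ and $y=\alpha(x^*-x)$. Let $r_i=(1-a_i^\top x^*)/(1-a_i^\top x)$, so that $0<r_i\le e^{5\Lambda}$ and $\tilde a_i^\top y=\alpha(1-r_i)\le\alpha$. H\"older's inequality gives
\[
\tilde a_i^\top B\tilde a_i\le r_i^{\alpha}\le\min\{1+\alpha(r_i-1),\ e^{5/8}\}.
\]
Thus $(B,y)$ is feasible, and $\log\det B$ has the claimed value.
\end{proof}

\begin{proposition}\label{prop:outer}
Algorithm~\ref{alg:outer} returns a $\gamma$-maximal ellipsoid. At each of its iterates,
\begin{equation}\label{eq:data}
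\|\tilde a_i\|\le e^{4\Lambda},\qquad \textstyle\sum_i\tilde a_i\tilde a_i^\top\succeq e^{-2\Lambda}I.
\end{equation}
\end{proposition}
\begin{proof}
By induction, all slacks at $x_k$ are at least $e^{-\alpha k}\ge e^{-4\Lambda}$, so Lemma~\ref{lem:outer} applies throughout. The gap $g_k=F(x^*)-\log\det B_k$ satisfies $g_0\le2n\log R$ and $g_{k+1}\le(1-\alpha/2)g_k+\epsilon_{\rm sub}$. The final gap is thus at most $2e^{-2\Lambda}n\log R+\epsilon\le2\epsilon$, and the volume ratio is at least $e^{-\epsilon}\ge\gamma$.

The first bound in \eqref{eq:data} holds because $\|a_i\|\le1$. For a unit vector $u$ we have $x_k+2Ru\notin P$, so some $\tilde a_i^\top u$ exceeds $1/(2R)\ge e^{-\Lambda}$. This gives the second bound.
\end{proof}

\section{Search directions that admit long steps}\label{sec:dir}
This section is independent of the previous one. In the application, $\delta$ and $\zeta$ are the relative changes of the multipliers and slacks. The matrices $E_j$ are, up to a negative factor, blocks of the relative change of $B$.

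\subsection{Setting}
Put $K=\Lambda^{10}$. The data are:
\begin{itemize}
\item a subspace $\Lc\subseteq\R^N$, given by independent equations;
\item weights $w\in\R^N$, a number $\Delta$ and a set $\mathcal I\subseteq[N]$;
\item for each $j\in[J]$, an integer $\tau_j\ge2$ and matrices $U_j\in\R^{N\times n}$, $V_j\in\R^{N\times n_j}$ and $A_j\in\R^{n\times n_j}$, where $1\le n_j\le n\le N$.
\end{itemize}
Define $H_j(e)=U_j^\top\Diag(e)V_j$ for $e\in\R^N$, with adjoint $H_j^*$, and put $O_j=A_j-H_j(\one)$. For tuples we write $\|E\|_F^2=\sum_j\|E_j\|_F^2$ and $\|Z\|_*=\sum_j\|Z_j\|_*$.

\begin{assumption}\label{ass}
We have $N\le8e^\Lambda$, $J\le2\Lambda$ and $e^{-\Lambda^2}\le\Delta\le e^{\Lambda^2}$. Moreover:
\begin{enumerate}
\item $\sum_iw_i\le\Delta$, $\sum_{i\in\mathcal I}w_i\le\Delta/100$, and $w_i\ge\Delta/(KN)$ for all $i$.
\item $\|U_j\|^2\le K$, $\|V_j\|^2\le K$, $\|A_j\|\le1$, and $\|O\|_F^2\le K\Delta$.
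\item $n_j\tau_j\le KN$, and $\|H_j(e)\|\le\tau_j$ whenever $|e|\le2+\delta$ for some $\delta\in\Lc$.
\end{enumerate}
\end{assumption}

\begin{definition}\label{def:good}
A \emph{direction} is a triple $(\delta,\zeta,E)$ with $\delta\in\Lc$ and $w\circ\zeta-\sum_jH_j^*(E_j)\in\Lc^\perp$. Its \emph{slope} and \emph{corrections} are
\[
\ell:=\ip\one{\delta+\zeta}_w+\textstyle\sum_j\ip{O_j}{E_j},\qquad Z_j:=H_j(\delta)-O_j-E_j .
\]
The direction is \emph{good} if
\begin{enumerate}
\item[(a)] $\delta,\zeta\ge-1-1/K$, and $\delta_i+\zeta_i\ge1$ for $i\in\mathcal I$;
\item[(b)] $\|E_j\|\le3\Lambda$ for all $j$;
\item[(c)] $\ell+\frac12\|E\|_F^2+\frac14\|Z\|_*\le-\sum_iw_i+\Delta/4$.
\end{enumerate}
\end{definition}

Newton-type directions have $Z=0$ and may violate (a) and (b) by polynomial factors. We let a direction evolve in time, push back against accumulated violations with exponential forces, and take a time average. Block $j$ must be reevaluated about $\tau_j$ times, which is affordable because it has only about $N/\tau_j$ columns. We cannot, however, pass a dense vector between the block and the linear system each time. The variables $\psi_j$ below slow down the signal that the block sends, and the variables $\nu$ make the signal that it receives sparse.

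\subsection{The flow}
Fix the constants
\[
\eta_1=K^{-2},\quad \eta_2=K^{-3},\quad \eta=K^{-10},\quad T=\Lambda^2,\quad h_j=\frac\eta{\tau_j},\quad b=\frac{\eta_1\Delta}{JN},\quad \varpi=\frac{\eta^2\Delta}{KN},
\]
and let $\rho_i=4$ for $i\in\mathcal I$ and $\rho_i=1/10$ otherwise. The state consists of piecewise linear functions $\theta,\psi_1,\dots,\psi_J:[0,T]\to\R^N$ that start at zero. Primes denote time derivatives. Put
\[
\phi=\theta+\textstyle\sum_j\psi_j,\qquad \mu^+=\rho\circ e^{\phi/\eta_1},\qquad \mu^-=\rho\circ e^{-\theta/\eta_1},\qquad \chi_j^\pm=e^{\pm\psi_j/\eta_2}.
\]
Each entry $e$ of these exponentials has a piecewise constant copy $\hat e$. The copy is \emph{reset} to $e$ at time zero and whenever $|\sqrt e-\sqrt{\hat e}|$ reaches $\eta$.

Block $j$ is \emph{refreshed} at the multiples of $h_j$. A refresh, defined below, produces a matrix $Z_j$ and a vector $\kappa_j\ge0$, which stay fixed until the next refresh. Let $f_j=H_j^*(Z_j)/w$. Call an index $i$ \emph{direct} for block $j$ if $\kappa_{ji}>\tau_j$, and set
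\[
\hat f_{ji}=f_{ji}\ \text{ for direct }i,\qquad \hat f_{ji}=\hat\chi^+_{ji}-\hat\chi^-_{ji}\ \text{ otherwise}.
\]
At each time, $\delta$ is the unique vector of $\Lc$ with
\begin{equation}\label{eq:system}
w\circ\delta+\sum_jH_j^*H_j(\delta)-w\circ\Bigl(\hat\mu^++\hat\mu^--2+\sum_j\hat f_j\Bigr)-\sum_jH_j^*(O_j)\in\Lc^\perp .
\end{equation}
The matrix of this system never changes. The velocities and the remaining components are
\begin{equation}\label{eq:flow}
\theta'=1+\delta-\hat\mu^+,\qquad \psi_j'=f_j-\hat f_j,\qquad \zeta=\hat\mu^--1-\phi',\qquad E_j=H_j(\delta)-O_j-Z_j .
\end{equation}

\paragraph{Refreshing a block.} We drop the index $j$. Let $t_k=kh$ and $\Theta(t)=\int_0^tE$. The block keeps vectors $\nu_k\in\R^N$, with $\nu_0=0$, and the matrices
\begin{equation}\label{eq:X}
X_k=\Theta(t_k)+H\bigl(\nu_k-2J\psi(t_k)\bigr).
\end{equation}
Define the convex function $\Psi_0$ and its Moreau envelope $\Psi$ by
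\[
\Psi_0(X)=\frac b2\tr\exp\begin{pmatrix}0&X\\X^\top&0\end{pmatrix},\qquad
\Psi(X)=\min_{X^\circ}\Bigl\{\Psi_0(X^\circ)+\frac\tau2\|X-X^\circ\|_F^2\Bigr\}.
\]
Let $X_k^\circ$ be the minimizer for $X=X_k$. Write the matrix exponential at $X_k^\circ$ as $\left(\begin{smallmatrix}\Gamma_1&\Gamma_0\\\Gamma_0^\top&\Gamma_2\end{smallmatrix}\right)$, and let $p_i^\top,q_i^\top$ be the rows of $U,V$. On $[t_k,t_{k+1})$ we use
\[
Z=\tau(X_k-X_k^\circ)=\nabla\Psi_0(X_k^\circ)=b\Gamma_0,\qquad \kappa_i=\frac{bK}{2w_i}\bigl(p_i^\top\Gamma_1p_i+q_i^\top\Gamma_2q_i\bigr).
\]

At time $t_{k+1}$ we set $\nu_{k+1}=\nu_k+\xi$, where $\xi$ is chosen to make $d+\xi$ sparse and $d$ is the increment of $\theta-2J\psi$ over the period. Let
\[
r_i=\min\Bigl\{1,\frac{|d_i|}\eta+\frac{d_i^2}{\eta h}\Bigr\},\qquad g_i=f_i+2\sinh\frac{\nu_{ki}}{\eta_2},\qquad \bar\kappa_i=2\kappa_i+\frac2{\eta_2}\cosh\frac{\nu_{ki}}{\eta_2}.
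\]
Index $i$ may be \emph{skipped} if $r_i<1$, in which case $\xi_i=-d_i$. It may be \emph{updated} if $r_i>0$, in which case $\xi_i=d_i/r_i-d_i$. We take the permitted option that minimizes
\begin{equation}\label{eq:choice}
w_i(g_i\xi_i+\bar\kappa_i\xi_i^2)+\varpi\cdot[\,i\text{ is updated}\,].
\end{equation}

\begin{lemma}\label{lem:identity}
At each time, $(\delta,\zeta,E)$ is a direction with corrections $Z_j$, and
\begin{equation}\label{eq:identity}
\ell+\|E\|_F^2+\textstyle\sum_j\ip{Z_j}{E_j}+\sum_iw_i=\ip{\hat\mu^++\theta'}{\hat\mu^--\phi'}_w .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:flow} and $w\circ f_j=H_j^*(Z_j)$, the vector $w\circ\zeta-\sum_jH_j^*(E_j)$ is the negative of the vector in \eqref{eq:system}. So the triple is a direction. Taking the inner product with $\delta\in\Lc$ gives
\[
\ip\delta\zeta_w=\textstyle\sum_j\ip{H_j(\delta)}{E_j}=\sum_j\ip{O_j+E_j+Z_j}{E_j}.
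\]
The right side of \eqref{eq:identity} equals $\ip{1+\delta}{1+\zeta}_w$, and expanding it proves the claim.
\end{proof}

\subsection{Estimates for one block}
We continue to omit $j$.

\begin{lemma}\label{lem:smooth}
During the period that starts at $t_k$,
\[
|f_i|\le\kappa_i,\qquad \textstyle\sum_iw_i\kappa_i\le K^2\Psi_0(X_k^\circ),\qquad \|Z\|_*\le\Psi_0(X_k^\circ),\qquad e^{\|X_k^\circ\|}\le2\Psi_0(X_k^\circ)/b .
\]
If $\|e\|_\infty\le1/(2K)$, then
\begin{equation}\label{eq:GT}
\tfrac12\Psi_0(X_k^\circ)\le\Psi_0(X_k^\circ+H(e))\le\Psi_0(X_k^\circ)+\ip fe_w+\textstyle\sum_iw_i\kappa_ie_i^2 .
\end{equation}
Finally, $\|\psi'\|_\infty\le4\tau$ at all times.
\end{lemma}
\begin{proof}
The matrix exponential is positive definite. Testing it on $(p_i,\pm q_i)$ gives $|f_i|\le\kappa_i$. The second bound follows from $\|U\|^2,\|V\|^2\le K$. If $s_l$ are the singular values of $X_k^\circ$, then $\|Z\|_*=b\sum_l\sinh s_l$ and $\Psi_0(X_k^\circ)\ge b\sum_l\cosh s_l$, which gives the other two.

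Let $Y=H(e)$ and $\mathcal Y=\left(\begin{smallmatrix}0&Y\\Y^\top&0\end{smallmatrix}\right)$. Then $\|\mathcal Y\|\le K\|e\|_\infty\le1/2$, and the lower bound in \eqref{eq:GT} follows from Weyl's inequality. For the upper bound, use the Golden--Thompson inequality $\tr e^{\mathcal X+\mathcal Y}\le\tr(e^{\mathcal X}e^{\mathcal Y})$ \cite[Section IX.3]{Bh} and $e^{\mathcal Y}\preceq I+\mathcal Y+\mathcal Y^2$. The linear term is $\ip Z{H(e)}=\ip fe_w$. The quadratic term is at most $\sum_iw_i\kappa_ie_i^2$, because
\[
YY^\top\preceq K\textstyle\sum_ie_i^2p_ip_i^\top,\qquad Y^\top Y\preceq K\sum_ie_i^2q_iq_i^\top .
\]

For direct $i$ we have $\psi_i'=0$, and otherwise $|f_i|\le\tau$. If $\chi_i^+\ge3\tau$, then $\hat\chi_i^+-\hat\chi_i^-\ge2\tau-1\ge\tau$, so $\psi_i'\le0$. Hence $\chi_i^+$ never exceeds $3\tau$, and the same holds for $\chi_i^-$ and for both copies. This proves the last claim.
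\end{proof}

Let $\Phi(\nu)=2\eta_2\sum_iw_i\cosh(\nu_i/\eta_2)$, and let $N_k$ be the number of updates made up to and including time $t_k$. For $t\in[t_k,t_{k+1})$, define the \emph{account} of the block by
\[
\V_j(t)=\Psi(X_k)+\Phi(\nu_k)+\varpi N_k+\int_{t_k}^t\bigl(\ip ZE-2J\ip f{\psi'}_w+\mathfrak r\bigr),
\]
where
\[
\mathfrak r=\eta\Bigl(\|E\|_F^2+8J^2\|\psi'\|_w^2+\sum_iw_i\bar\kappa_i+\Delta+2\|\theta'-2J\psi'\|_w^2\Bigr).
\]

\begin{lemma}\label{lem:account}
On $[t_k,t_{k+1})$ we have $\V_j\ge\frac12\Psi_0(X_k^\circ)+\Phi(\nu_k)+\varpi N_k$. The account does not increase at a refresh.
\end{lemma}
\begin{proof}
We first study the rounding. Both permitted options satisfy $|\xi_i|\le\eta$: if $r_i=1$ then $\xi_i=0$, and otherwise $d_i$ and $d_i/r_i$ have the same sign and absolute value at most $\eta$. If $i$ were updated at random with probability $r_i$, then $\xi_i$ would have mean zero and variance at most $\eta h$. The minimum of \eqref{eq:choice} is therefore at most $\eta hw_i\bar\kappa_i+\varpi r_i$. Since $r_i\le(h+2d_i^2/h)/\eta$ and $\varpi\le\eta^2w_i$, summing over $i$ and using Cauchy--Schwarz in time gives
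\begin{equation}\label{eq:round}
\sum_iw_i(g_i\xi_i+\bar\kappa_i\xi_i^2)+\varpi(N_{k+1}-N_k)\le\eta\int_{t_k}^{t_{k+1}}\Bigl(\sum_iw_i\bar\kappa_i+\Delta+2\|\theta'-2J\psi'\|_w^2\Bigr).
\end{equation}

Next let $a(t)=-2J(\psi(t)-\psi(t_k))$. It vanishes on direct indices, and $\|a(t)\|_\infty\le8J\eta$ by Lemma~\ref{lem:smooth}. For $\|\xi\|_\infty\le\eta$, put
\[
Q(t,\xi)=\Psi_0\bigl(X_k^\circ+H(a(t)+\xi)\bigr)+\frac\tau2\|X_k-X_k^\circ+\Theta(t)-\Theta(t_k)\|_F^2 .
\]
Apply \eqref{eq:GT} to the first term and expand the second. We have $\kappa_i\le\tau$ wherever $a_i\ne0$, and $\tau h=\eta$. Cauchy--Schwarz in time then yields
\begin{equation}\label{eq:Q}
\begin{aligned}
Q(t,\xi)\le\Psi(X_k)&+\int_{t_k}^t\bigl(\ip ZE-2J\ip f{\psi'}_w+\eta\|E\|_F^2+8J^2\eta\|\psi'\|_w^2\bigr)\\
&+\textstyle\sum_iw_i(f_i\xi_i+2\kappa_i\xi_i^2).
\end{aligned}
\end{equation}
By \eqref{eq:GT}, $Q(t,0)\ge\frac12\Psi_0(X_k^\circ)$. This proves the first claim.

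For the second, \eqref{eq:X} and the definition of $\Psi$ give $\Psi(X_{k+1})\le Q(t_{k+1},\xi)$. The inequality $e^u\le1+u+u^2$ for $|u|\le1$ gives
\[
\Phi(\nu_{k+1})\le\Phi(\nu_k)+\textstyle\sum_iw_i\bigl((g_i-f_i)\xi_i+(\bar\kappa_i-2\kappa_i)\xi_i^2\bigr).
\]
Adding this to \eqref{eq:Q} and using \eqref{eq:round} shows that $\V_j(t_{k+1})\le\V_j(t_{k+1}^-)$.
\end{proof}

\subsection{An energy inequality}
Define the energy and the dissipation by
\[
\V=\eta_1\ip\one{\mu^++\mu^-}_w+2J\eta_2\sum_j\ip\one{\chi_j^++\chi_j^-}_w+\sum_j\V_j,\qquad
\D=\|\theta'\|_w^2+J\sum_j\|\psi_j'\|_w^2 .
\]
The energy is continuous except for downward jumps at refreshes. Since $\Psi(0)\le bN$, we have $\V(0)\le10\eta_1\Delta$.

\begin{proposition}\label{prop:energy}
The flow is defined on all of $[0,T]$, and outside finitely many times
\begin{equation}\label{eq:energy}
\V'+\ell+\tfrac34\|E\|_F^2+\tfrac14\D\le-\textstyle\sum_iw_i+0.23\Delta+\eta_1\V .
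\end{equation}
Moreover, $\V\le K^2\Delta$, $\int_0^T(\|E\|_F^2+\D)\le K^2\Delta$, and for every block
\begin{equation}\label{eq:small}
|\psi_j|,\,|\nu_k|\le2\Lambda\eta_2,\qquad |\phi-\theta|\le\eta_1/10,\qquad |\theta|,\,|\phi|\le3\Lambda\eta_1,\qquad \|X_k^\circ\|\le2\Lambda .
\end{equation}
\end{proposition}
\begin{proof}
Consider an initial interval on which $\V\le K^2\Delta$. By Lemma~\ref{lem:account} and $w_i\ge\Delta/(KN)$, every entry of $\mu^\pm$, $\chi_j^\pm$ and $e^{\pm\nu_k/\eta_2}$ is at most $K^6N\le e^{2\Lambda}/10$. This bounds $|\psi_j|$ and $|\nu_k|$, and hence $|\phi-\theta|$. It also bounds $\phi$ and $-\theta$ from above, and hence $|\theta|$ and $|\phi|$. Lemma~\ref{lem:smooth} gives $\|X_k^\circ\|\le\log(4K^4JN)\le2\Lambda$. So \eqref{eq:small} holds. All velocities are bounded, and therefore resets do not accumulate.

Call a quantity \emph{negligible} if its absolute value is at most $\eta K^7(\V+\Delta+\D+\|E\|_F^2)$. For each of the exponential vectors $e$, the reset rule gives $(\hat e_i-e_i)^2\le8\eta^2(e_i+1)$, so
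\[
\|\hat e-e\|_w^2\le\eta^2K^4(\V+\Delta).
\]
Consequently $2J\ip{\hat e-e}v_w$ is negligible when $v$ is $\theta'$, $\phi'$ or $\psi_j'$. Lemmas~\ref{lem:smooth} and~\ref{lem:account} give $\sum_iw_i\bar\kappa_i\le2K^6\V$, so each $\mathfrak r$ is negligible as well. Below, $\approx$ and $\lesssim$ hold up to $\Oh(\Lambda)$ negligible terms.

We estimate the right side of \eqref{eq:identity}. By \eqref{eq:small}, $\mu_i^+\mu_i^-\le e^{0.1}\rho_i^2$. The reset rule then gives $\hat\mu_i^+\hat\mu_i^-\le\frac43\rho_i^2+18\eta^2(\mu_i^++\mu_i^-+1)$. Hence
\begin{align*}
\ip{\hat\mu^+}{\hat\mu^-}_w&\lesssim\tfrac43\textstyle\sum_iw_i\rho_i^2\le0.227\Delta,\\
\ip{\hat\mu^-}{\theta'}_w-\ip{\hat\mu^+}{\phi'}_w&\approx-\bigl(\eta_1\ip\one{\mu^++\mu^-}_w\bigr)',\\
-\ip{\theta'}{\phi'}_w&\le-\tfrac12\|\theta'\|_w^2+\tfrac J2\textstyle\sum_j\|\psi_j'\|_w^2 .
\end{align*}
On the left side, we use $f_j=\psi_j'+\hat f_j$ and the fact that $\psi_j'$ vanishes on direct indices:
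\[
\ip{Z_j}{E_j}\approx\V_j'+2J\ip{f_j}{\psi_j'}_w\approx\V_j'+2J\|\psi_j'\|_w^2+\bigl(2J\eta_2\ip\one{\chi_j^++\chi_j^-}_w\bigr)'.
\]
The negligible terms sum to at most $\eta_1(\V+\Delta+\D+\|E\|_F^2)$. Substituting into \eqref{eq:identity} gives
\[
\V'+\ell+\|E\|_F^2+\tfrac12\D\le-\textstyle\sum_iw_i+0.227\Delta+\eta_1(\V+\Delta+\D+\|E\|_F^2),
\]
which implies \eqref{eq:energy}.

It remains to bound $\V$. By \eqref{eq:flow}, $\delta+\zeta=\hat\mu^++\hat\mu^--2-\sum_j\psi_j'$. Therefore
\[
\ell\ge-2\Delta-\sqrt{\Delta\D}-\sqrt{K\Delta}\,\|E\|_F\ge-(K+4)\Delta-\tfrac18\D-\tfrac14\|E\|_F^2 .
\]
With \eqref{eq:energy}, this gives $\V'+\frac12\|E\|_F^2+\frac18\D\le3K\Delta$. Integrating,
\[
\V(t)+\tfrac18\int_0^t(\|E\|_F^2+\D)\le4K\Lambda^2\Delta\le K^2\Delta/8 .
\]
So $\V$ never reaches $K^2\Delta$, and the interval extends to $T$.
\end{proof}

\subsection{Averaging and arithmetic cost}
For a function $g$ on $[0,T]$, let $\av g=(1-e^{-T})^{-1}\int_0^Te^{-t}g(t)\,dt$. If $g$ is continuous and piecewise smooth, integration by parts gives
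\begin{equation}\label{eq:parts}
\av{g'}=\av g+\frac{e^{-T}g(T)-g(0)}{1-e^{-T}} .
\end{equation}

\begin{lemma}\label{lem:good}
The direction $(\bar\delta,\bar\zeta,\bar E)=\av{(\delta,\zeta,E)}$ is good.
\end{lemma}
\begin{proof}
Directions form a linear space. The average has slope $\av\ell$ and corrections $\bar Z_j=\av{Z_j}$.

\emph{Property (a).} By \eqref{eq:small} and \eqref{eq:parts}, both $|\av{\theta'}|$ and $|\av{\phi'}|$ are at most $6\Lambda\eta_1\le1/K$. The lower bounds follow from
\[
\bar\delta=\av{\hat\mu^+}-1+\av{\theta'},\qquad \bar\zeta=\av{\hat\mu^-}-1-\av{\phi'} .
\]
For $i\in\mathcal I$, we have $\mu_i^+\mu_i^-\ge16e^{-0.1}$. So $\hat\mu_i^++\hat\mu_i^-\ge3.5$ at all times, and $\bar\delta_i+\bar\zeta_i\ge1$.

\emph{Property (c).} Since $\V\ge0$ has only downward jumps, $\av{\V'}\ge\av\V-2\V(0)$. Averaging \eqref{eq:energy} gives
\[
\av\ell+\tfrac34\av{\|E\|_F^2}+\tfrac12\av\V\le-\textstyle\sum_iw_i+\Delta/4 .
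\]
Lemmas~\ref{lem:smooth} and~\ref{lem:account} give $\V\ge\frac12\|Z\|_*$. Now apply Jensen's inequality.

\emph{Property (b).} Fix a block and omit its index. We have $E=H(\hat\mu^++\theta')-A-Z$. Together with \eqref{eq:X}, this gives, for $t\in[t_k,t_{k+1})$,
\begin{equation}\label{eq:Theta}
\Theta(t)=X_k^\circ+\Bigl(\frac1\tau-(t-t_k)\Bigr)Z-(t-t_k)A+H(e(t))+H\Bigl(\int_{t_k}^t\hat\mu^+\Bigr).
\end{equation}
Here $e(t)=\theta(t)-\theta(t_k)-\nu_k+2J\psi(t_k)$. By \eqref{eq:small}, $\|e(t)\|_\infty\le1/K$, so $\|H(e(t))\|\le1$.

We average \eqref{eq:Theta}. The weighted mean of $t-t_k$ is the same on every period, so the second term averages to $c\bar Z$ for some $c\in[0,1/\tau]$. Exchanging the order of integration gives
\[
0\le\av{\textstyle\int_{t_k}^t\hat\mu^+}\le h\,\av{\hat\mu^+}\le h(2+\bar\delta).
\]
By part 3 of Assumption~\ref{ass}, the average of the last term has norm at most $h\tau\le1$.

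Proposition~\ref{prop:energy} gives $\|\Theta(T)\|_F\le K\sqrt{T\Delta}$, so \eqref{eq:parts} yields $\|\bar E-\av\Theta\|\le1$. Altogether, $\|\bar E-c\bar Z\|\le2\Lambda+4$. Finally, $\bar Z=H(1+\bar\delta)-A-\bar E$, and $\|H(1+\bar\delta)\|\le\tau$ because $|1+\bar\delta|\le2+\bar\delta$. Therefore $(1+c)\|\bar E\|\le2\Lambda+6\le3\Lambda$.
\end{proof}

\begin{lemma}\label{lem:count}
The total number of resets, refreshes and updates is $\Ot(N)$. So is the number of direct indices, summed over all refreshes.
\end{lemma}
\begin{proof}
Consider one exponential vector $e$, and let $v$ be the corresponding velocity $\phi'$, $\theta'$ or $\psi_j'$. Between two resets, $\sqrt{e_i}$ moves by $\eta$. So the number of resets after time zero is at most
\[
\frac1{\eta\eta_2}\int_0^T\sum_i\sqrt{e_i}\,|v_i|\le\frac1{\eta\eta_2}\Bigl(\int_0^T\sum_ie_i\Bigr)^{1/2}\Bigl(\int_0^T\sum_iv_i^2\Bigr)^{1/2}.
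\]
Both integrals on the right are $\Ot(N)$, by Proposition~\ref{prop:energy} and $w_i\ge\Delta/(KN)$.

Block $j$ has $T/h_j=\Ot(\tau_j)$ refreshes, and $\tau_j\le KN$. At each refresh $\sum_i\kappa_{ji}=\Ot(N)$ by Lemmas~\ref{lem:smooth} and~\ref{lem:account}, so only $\Ot(N/\tau_j)$ indices are direct. There are at most $K^2\Delta/\varpi=\Ot(N)$ updates, because each one adds $\varpi$ to the lower bound in Lemma~\ref{lem:account}.
\end{proof}

\begin{theorem}\label{thm:dir}
Under Assumption~\ref{ass}, a good direction can be computed deterministically in $\Ot(N^\omega)$ operations.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:good}, it suffices to simulate the flow and its averages.

\emph{The linear system.} In $\Ot(N^\omega)$ operations we form the matrices $U_jU_j^\top$ and $U_jA_j$, the matrix $\sum_jH_j^*H_j=\sum_j(U_jU_j^\top)\circ(V_jV_j^\top)$, and the $N\times N$ solution operator of \eqref{eq:system}. A change in one entry of $\hat\mu^\pm$ or $\hat f_j$ then changes $\delta$ by a multiple of one column. An entry of $\hat f_j$ changes only at a reset, or at a refresh before or after which the index is direct. By Lemma~\ref{lem:count}, there are $\Ot(N)$ such changes. Between resets and refreshes, $\theta$ and $\psi_j$ are affine in time. Finding the next event and advancing all vectors and their integrals thus costs $\Oh(JN)$. The total for this part is $\Ot(N^2)$.

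\emph{The blocks.} Omit the index $j$, except in $n_j$ and $\tau_j$. By \eqref{eq:X},
\[
X_{k+1}=X_k+h\bigl(H(\hat\mu^+(t_k))-A-Z\bigr)+H(e_k),\qquad e_k=d+\xi+\int_{t_k}^{t_{k+1}}\bigl(\hat\mu^+-\hat\mu^+(t_k)\bigr).
\]
The vector $e_k$ is supported on the indices that were updated or reset in this period. We maintain $X_k$ and $H(\hat\mu^+(t_k))$, together with their products with $U$. If $e$ has $r$ nonzero entries, then $H(e)$ and $UH(e)=(UU^\top)\Diag(e)V$ are products of matrices of sizes at most $N\times r$ and $r\times n_j$. They cost $\Oh(N(r+n_j)n_j^{\omega-2})$.

By orthogonal invariance, $X_k^\circ$ has the same singular vectors as $X=X_k$. A singular value $s$ of $X$ becomes the root $s^\circ$ of $s^\circ+(b/\tau)\sinh s^\circ=s$. Hence
\[
Z=Xg_0(X^\top X),\qquad \Gamma_1=I+Xg_1(X^\top X)X^\top,\qquad \Gamma_2=g_2(X^\top X),
\]
where $g_0(s^2)=b\sinh(s^\circ)/s$, $g_1(s^2)=(\cosh s^\circ-1)/s^2$ and $g_2(s^2)=\cosh s^\circ$. So $Z$, $UZ$, $f$ and $\kappa$ are obtained from $X$, $UX$ and $V$ by one diagonalization of order $n_j$ and a few multiplications by $n_j\times n_j$ matrices. This costs $\Ot(Nn_j^{\omega-1})$.

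Summing over the $\Ot(\tau_j)$ refreshes and using Lemma~\ref{lem:count}, block $j$ costs
\[
\Ot\bigl(\tau_jNn_j^{\omega-1}+N^2n_j^{\omega-2}\bigr)=\Ot(N^2n_j^{\omega-2})=\Ot(N^\omega),
\]
because $\tau_jn_j\le KN$. At the end we form $\bar E_j=H_j(\bar\delta)-O_j-\bar Z_j$.
\end{proof}

\section{Solving the subproblems and overall arithmetic complexity}\label{sec:ipm}
Fix an iterate $x$ of Algorithm~\ref{alg:outer}, so that \eqref{eq:data} holds, and write $\opt=\opt(x)$.

\subsection{A penalized primal--dual pair}
Write the $3m$ constraints of \eqref{eq:S} as $v_i^\top Bv_i+d_i^\top y\le c_i$. We allow a violation $\pi_i\ge0$ at the price $u_i$ per unit. For the three families, $(v_i,d_i,c_i,u_i)$ has the form
\[
(\tilde a,\tilde a,1,3),\qquad(\tilde a,0,3,3),\qquad(0,\tilde a,\alpha,2n/\alpha).
\]
A \emph{primal point} is a triple $(B,y,\pi)$ with $B\succ0$ and positive slack vector
\[
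z=\bigl((c_i+\pi_i-v_i^\top Bv_i-d_i^\top y)_{i\le3m};\ \pi;\ 2R\one-y;\ 2R\one+y\bigr)\in\R^N,\qquad N=6m+2n .
\]
A \emph{dual point} is a positive vector $\lambda=(\lambda^1;\lambda^2;\lambda^3;\lambda^4)\in\R^N$ with
\begin{equation}\label{eq:dual}
\lambda^1+\lambda^2=u,\qquad \textstyle\sum_i\lambda_i^1d_i+\lambda^3-\lambda^4=0 .
\end{equation}
Let $G$ be the coefficient matrix of \eqref{eq:dual}, and put $v_i=0$ for $i>3m$. Then $G$ has full row rank, and $z$ equals a constant vector minus $G^\top(-\pi;y)+(v_i^\top Bv_i)_i$. Define
\[
M=\textstyle\sum_i\lambda_iv_iv_i^\top,\qquad W=\sum_{i\le3m}u_iv_iv_i^\top=6\sum_{i\le m}\tilde a_i\tilde a_i^\top,
\]
so that $M\preceq W$. For any factorization $B=CC^\top$, let $Y=C^\top MC$. The \emph{gap} of a primal--dual pair is
\begin{equation}\label{eq:gap}
\begin{aligned}
\G&:=\lambda^\top z+D(Y)\\
&\phantom{:}=\bigl[c^\top\lambda^1+2R\one^\top(\lambda^3+\lambda^4)-\log\det M-n\bigr]-\bigl[\log\det B-u^\top\pi\bigr].
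\end{aligned}
\end{equation}
The first line is nonnegative whenever $z\ge0$. Hence the first bracket is at least $\opt$.

\begin{lemma}\label{lem:penalty}
Every pair satisfies $\sum_i\pi_i\le\G$. The point $\frac\alpha{\alpha+\G}(B,y)$ is feasible for \eqref{eq:S}, with value at least $\opt-(1+n/\alpha)\G$.
\end{lemma}
\begin{proof}
Let $p$ be the largest $\pi_i$ in the third family, and multiply $(B,y)$ by $\alpha/(\alpha+p)$. This lowers $\log\det B$ by at most $np/\alpha$. The third family now holds, and every other constraint is still violated by at most $\pi_i$.

Each other constraint reads $v_i^\top Bv_i\le r$ with $r\ge1/2$. If $q=v_i^\top Bv_i>r$, subtract $(1-r/q)Bv_iv_i^\top B/q$ from $B$. This repairs the constraint, harms no other, and multiplies $\det B$ by $r/q\ge e^{-2\pi_i}$. After all repairs the point is feasible. By the choice of $u$, the original point therefore satisfies
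\[
\opt\ge\log\det B-u^\top\pi+\textstyle\sum_i\pi_i\ge\opt-\G+\sum_i\pi_i .
\]
This proves the first claim and shows that $\log\det B\ge\opt-\G$. The second claim follows because $\pi_i\le\G$ and $c_i\ge\alpha$.
\end{proof}

It thus suffices to reach $\G\le\epsilon_{\rm gap}:=\epsilon_{\rm sub}/(1+n/\alpha)$. Put $\beta_0=\epsilon_{\rm gap}/(\Lambda^7\tr W)$. By \eqref{eq:data}, both $\epsilon_{\rm gap}$ and $\beta_0$ are at least $e^{-\Oh(\Lambda)}$. Call a pair \emph{regular} if
\begin{equation}\label{eq:regular}
\lambda_iz_i\ge\frac\G{200N}\ \text{ for all }i,\qquad B\succeq\beta_0I,\qquad Y\preceq4\Lambda^7I,\qquad\tr(BW)\le2\Lambda^7N .
\end{equation}

\begin{lemma}\label{lem:start}
A regular pair with gap $\G_0\le e^{\Oh(\Lambda)}$ can be written down explicitly. Every regular pair with $\epsilon_{\rm gap}\le\G\le\G_0$ satisfies $Y\succeq e^{-\Oh(\Lambda)}I$.
\end{lemma}
\begin{proof}
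Take $B=\beta_0I$, $y=0$, $\pi=\Omega/u$ and $\lambda^1=\lambda^2=u/2$. With $e=\sum_i\lambda_i^1d_i$, take $\lambda^3=\Omega/(4R)+\max\{-e,0\}$ and $\lambda^4=\Omega/(4R)+\max\{e,0\}$. By \eqref{eq:data}, some $\Omega=e^{\Oh(\Lambda)}$ makes all products $\lambda_iz_i$ lie in $[\Omega/2,\Omega]$ and gives $D(Y)\le\Omega$. Then $\G_0\le2N\Omega$, and \eqref{eq:regular} holds.

For the second claim, Lemma~\ref{lem:penalty} gives $z_i\le e^{\Oh(\Lambda)}$. So \eqref{eq:regular} gives $\lambda_i\ge e^{-\Oh(\Lambda)}$. Now use \eqref{eq:data} and $B\succeq\beta_0I$.
\end{proof}

\subsection{One phase}
Let $\sigma=\Lambda^{-6}$ be the step length.

\begin{proposition}\label{prop:phase}
From a regular pair with $\epsilon_{\rm gap}\le\G\le\G_0$, one can compute in $\Ot(m^\omega)$ operations a regular pair with gap at most $(1-\sigma/4)\G$.
\end{proposition}
\begin{proof}
\emph{Step 1: the blocks.} Choose the factor $C$ so that $\widehat W=C^\top WC$ is diagonal. Group the coordinates $[n]$ by the diagonal entries of $\widehat W$. Group $1$ has the entries at most $2$, and group $j\ge2$ has those in $(2^{j-1},2^j]$. Empty groups are ignored. Let $n_j$ be the size of group $j$, and put $\tau_j=2^{j+2}$. Since $\tr\widehat W\le2\Lambda^7N$, there are at most $2\Lambda$ groups and $n_j\tau_j\le KN$.

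Let $\Pi_j\in\R^{n\times n_j}$ select group $j$. Let $Q_j$ be diagonal, with entries $1$ on earlier groups, $1/2$ on group $j$ and $0$ on later groups. Every symmetric matrix $A$ satisfies
\begin{equation}\label{eq:split}
A=2\textstyle\sum_j\sym\bigl((Q_jA\Pi_j)\Pi_j^\top\bigr).
\end{equation}
Put $\bar v_i=\sqrt{\lambda_i}\,C^\top v_i$ and $H(e)=\sum_ie_i\bar v_i\bar v_i^\top$, so that $H(\one)=Y$. Let $U_j$ and $V_j$ have the rows $\bar v_i^\top Q_j$ and $\bar v_i^\top\Pi_j$, and let $A_j=Q_j\Pi_j$. Then
\[
H_j(e)=Q_jH(e)\Pi_j,\qquad O_j=Q_j(I-Y)\Pi_j .
\]
The remaining data are
\[
\Lc=\{\delta:G(\lambda\circ\delta)=0\},\quad w=\frac{\lambda\circ z}{\Lambda^2},\quad \Delta=\frac\G{\Lambda^2},\quad \mathcal I=\Bigl\{i:\lambda_iz_i\le\frac\G{100N}\Bigr\}.
\]

We check Assumption~\ref{ass}. Part 1 follows from \eqref{eq:regular}. For part 2, $\|U_j\|^2$ and $\|V_j\|^2$ are at most $\|Y\|\le4\Lambda^7$, and Lemma~\ref{lem:div} gives
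\begin{equation}\label{eq:offset}
\|O\|_F^2\le\|Y-I\|_F^2\le8\Lambda^7D(Y)\le K\Delta .
\end{equation}
For part 3, let $|e|\le2+\delta$ with $\delta\in\Lc$, so that $\delta\ge-2$. The first equation of \eqref{eq:dual} gives $\lambda_i^1\delta_i^1=-\lambda_i^2\delta_i^2\le2\lambda_i^2$. Hence $\lambda_i|e_i|\le2u_i$ for $i\le3m$, and $-2\widehat W\preceq H(e)\preceq2\widehat W$. It follows that
\[
\|H_j(e)\|\le2\|Q_j\widehat W^{1/2}\|\,\|\widehat W^{1/2}\Pi_j\|\le2^{j+1}\le\tau_j .
\]

\emph{Step 2: the long step.} Compute a good direction $(\delta,\zeta,E)$ by Theorem~\ref{thm:dir}, and set
\[
S=-\Lambda^2\textstyle\sum_j\sym(Q_jE_j\Pi_j^\top),\quad B^+=C(I+\sigma S)C^\top,\quad \lambda^+=\lambda\circ(1+\sigma\delta),\quad z^+=z\circ(1+\sigma\zeta).
\]
We have $\bar v_i^\top S\bar v_i=-\Lambda^2\sum_jH_j^*(E_j)_i$ and $\Lc^\perp=\lambda\circ\operatorname{range}G^\top$. The definition of a direction therefore says that $\lambda^+$ satisfies \eqref{eq:dual} and that $z^+$ is the slack vector of some $(B^+,y^+,\pi^+)$. We read $y^+$ and $\pi^+$ off from $z^+$. Property (a) gives $\lambda^+,z^+>0$. Property (b) gives $\sigma\|S\|\le6\sigma\Lambda^4\le1/2$, so $B^+\succ0$.

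For $i\in\mathcal I$, we have $\delta_i,\zeta_i\ge-2$ and $\delta_i+\zeta_i\ge1$, which imply $(1+\sigma\delta_i)(1+\sigma\zeta_i)\ge1$. Every other product $\lambda_iz_i$ is multiplied by at least $1/2$. Hence
\begin{equation}\label{eq:central}
\lambda_i^+z_i^+\ge\G/(200N)\quad\text{for all }i.
\end{equation}

\emph{Step 3: decrease of the gap.} By \eqref{eq:gap}, $\lambda^\top z+\tr(BM)$ is affine along the step, so its change equals $\sigma$ times its initial derivative. Therefore
\[
\G^+-\G=\sigma\bigl(\Lambda^2\ip\one{\delta+\zeta}_w+\tr(YS)\bigr)-\log\det(I+\sigma S)+D(Y+\sigma H(\delta))-D(Y).
\]
We have $\tr((Y-I)S)=\Lambda^2\sum_j\ip{O_j}{E_j}$ and $\|S\|_F^2\le\Lambda^4\|E\|_F^2$. Part 3 of Lemma~\ref{lem:div} and property (c) now give
\begin{equation}\label{eq:primal}
\G^+-\G\le\sigma\Bigl(-\lambda^\top z+\frac\G4-\frac{\Lambda^2}4(\|E\|_F^2+\|Z\|_*)\Bigr)+D(Y+\sigma H(\delta))-D(Y).
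\end{equation}

Let $\vartheta=K/(K+2)$ and $Y_\vartheta=Y+\vartheta H(\delta)$. By (a) and Lemma~\ref{lem:start}, $Y_\vartheta\succeq Y/(K+2)\succeq e^{-\Oh(\Lambda)}I$. Since $Q_j(Y+H(\delta)-I)\Pi_j=E_j+Z_j$, identity \eqref{eq:split} gives
\[
Y_\vartheta-I=\Bigl[(1-\vartheta)(Y-I)+2\vartheta\sum_j\sym(E_j\Pi_j^\top)\Bigr]+2\vartheta\sum_j\sym(Z_j\Pi_j^\top).
\]
Apply part 2 of Lemma~\ref{lem:div} to this decomposition, and use \eqref{eq:offset}:
\[
D(Y_\vartheta)\le\Oh(\Lambda)\bigl(\|E\|_F^2+\|Z\|_*+\Lambda^7K^{-2}D(Y)\bigr)\le\frac{\Lambda^2}8(\|E\|_F^2+\|Z\|_*)+\frac{D(Y)}{20}.
\]
By convexity,
\[
D(Y+\sigma H(\delta))-D(Y)\le\frac\sigma\vartheta\bigl(D(Y_\vartheta)-D(Y)\bigr)\le2\sigma D(Y_\vartheta)-\sigma D(Y).
\]
Substituting into \eqref{eq:primal} yields $\G^+-\G\le\sigma(-\lambda^\top z-0.9D(Y)+\G/4)\le-\sigma\G/2$.

\emph{Step 4: restoring regularity.} We make three adjustments to the primal point. None of them decreases a slack, and we read their effect on the gap from the second line of \eqref{eq:gap}.

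First, let $B^+=C_+C_+^\top$, let $Y_+$ be the corresponding matrix $Y$, and replace $B^+$ by $C_+\varphi(Y_+)C_+^\top$, where
\[
\varphi(s)=\Bigl(1+\frac{(s-1)^2}{\Lambda^7(1+s)}\Bigr)^{-1}\le1 .
\]
Since $s\varphi(s)\le3\Lambda^7$, the new $Y$ is at most $3\Lambda^7I$. By \eqref{eq:scalar}, the gap grows by at most $2D(Y_+)/\Lambda^7\le2\G/\Lambda^7$.

Second, if $\tr(BW)>\Lambda^7N$ for the current $B$, scale $B$ down until equality holds. The factor is at least $1/4$, because $\sigma\|S\|\le1/2$. The second family of constraints and Lemma~\ref{lem:penalty} give $\tr(BW)\le18m+6\G$, so this case requires $\G\ge\Lambda^7N/7$. The gap then grows by at most $n\log4\le2\G/\Lambda^7$.

Third, add $\beta_0I$ to $B$ and $\beta_0\|v_i\|^2$ to $\pi_i$. This increases the gap, $\|Y\|$ and $\tr(BW)$ by at most $\beta_0\tr W=\epsilon_{\rm gap}/\Lambda^7$.

The gap has grown by at most $5\G/\Lambda^7\le\sigma\G/4$ in total. In view of \eqref{eq:central}, the final pair is regular. Apart from Theorem~\ref{thm:dir}, the phase uses $\Ot(1)$ products, inversions, factorizations and diagonalizations of order $\Oh(m)$.
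\end{proof}

\subsection{Approximating the nonrational operations}\label{sec:precision}
We now remove the conventions of Section~\ref{sec:prelim}. In the real-number model, Sobczyk \cite{Sob} diagonalizes a symmetric matrix of order $k$ and norm at most one deterministically, with backward and orthogonality errors at most $\varepsilon$, in $\Oh(k^\omega\log k+k^2\,\mathrm{polylog}(k/\varepsilon))$ operations. All arguments of our nonrational functions, and the Lipschitz constants of $g_0,g_1,g_2$ on the relevant range, are at most $e^{\Oh(\Lambda^2)}$. The numbers $\Delta$, $w_i$ and $b$ are at least $e^{-\Oh(\Lambda^2)}$. We evaluate all scalar and matrix functions with error $e^{-\Lambda^3}$, which costs only a factor $\Lambda^{\Oh(1)}$. The proofs tolerate these errors for the following reasons.

\begin{itemize}
\item Lemma~\ref{lem:identity} holds for arbitrary values of $Z_j$ and of the copies. We use the computed $g_0(X^\top X)$ in both $Z$ and $UZ$, and the same computed convex weights in all averages. The output is then exactly a direction, so feasibility is exact.
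\item We round the numbers $\kappa_i$ upward. The errors in $Z$ and in \eqref{eq:choice} perturb \eqref{eq:round} and \eqref{eq:Q} at a rate of $e^{-\Lambda^3+\Oh(\Lambda^2)}$ per unit time. Doubling the term $\eta\Delta$ in $\mathfrak r$ covers this.
\item A reset may be made at any time when $|\sqrt e-\sqrt{\hat e}|\in[\eta/2,\eta]$, to any value within $\eta/4$ in this distance. This changes Lemma~\ref{lem:count} by a constant factor.
\item In Step 1 we orthonormalize the computed eigenvectors exactly. Then $\widehat W$ is diagonal up to a tiny error, which the spare factor $2$ in $\tau_j$ absorbs.
\item The proofs of Lemma~\ref{lem:good} and Proposition~\ref{prop:phase} have relative slack at least $\Lambda^{-\Oh(1)}$. This absorbs the remaining errors in the averages and in $\G$.
\end{itemize}

\subsection{Arithmetic counts}
\begin{theorem}\label{thm:main}
Given $a_1,\dots,a_m$ and $R$ as in \eqref{eq:P}, and $\gamma\in(0,1)$, one can deterministically compute a $\gamma$-maximal ellipsoid $\E(x,B)\subseteq P$ in
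\[
m^\omega\bigl(\log(mR/\epsilon)\bigr)^{\Oh(1)}
\]
arithmetic operations, where $\epsilon=\min\{1,\log(1/\gamma)\}$.
\end{theorem}
\begin{proof}
Starting from the pair in Lemma~\ref{lem:start}, $\Oh(\Lambda^7)$ applications of Proposition~\ref{prop:phase} reduce the gap to $\epsilon_{\rm gap}$. Lemma~\ref{lem:penalty} then gives the point required by Algorithm~\ref{alg:outer}. That algorithm has $32\Lambda^2$ iterations, and it is correct by Proposition~\ref{prop:outer}.
\end{proof}

\begin{corollary}\label{cor:mince}
Given $m$ points that affinely span $\R^n$, a covering ellipsoid of volume at most $1/\gamma$ times the minimum can be computed deterministically in $m^\omega(\log(m/\epsilon))^{\Oh(1)}$ operations.
\end{corollary}
\begin{proof}
Append the coordinate $1$ to each point to obtain $h_i\in\R^{n+1}$. By the lifting of \cite{KT,Kh}, it suffices to solve the origin-centered covering problem for the points $\pm h_i$ within the same volume factor. Change coordinates so that $\sum_ih_ih_i^\top=I$. Then $\{x:|h_i^\top x|\le1,\ i\in[m]\}$ satisfies \eqref{eq:P} with $R=\sqrt m$, and Theorem~\ref{thm:main} gives a $\gamma$-maximal $\E(x,B)$. By symmetry and convexity, $\E(0,B)$ is also inscribed. Its polar is the required covering ellipsoid.
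\end{proof}

\begin{proposition}\label{prop:lower}
Suppose that the center $x$ and the matrix $B$ of a $\gamma$-maximal ellipsoid can always be computed in $m^\beta(\log(mR/\epsilon))^{\Oh(1)}$ operations, where $\beta\ge2$. Then the integer product of two $k\times k$ matrices with entries in $\{0,1\}$ can be computed in $k^\beta(\log k)^{\Oh(1)}$ operations.
\end{proposition}
\begin{proof}
For such matrices $U$ and $V$, let
\[
C=\begin{pmatrix}I&-U&0\\0&I&-V\\0&0&I\end{pmatrix},\qquad P=\{x:\|Cx\|_\infty\le1\}.
\]
Here $m=6k$, and \eqref{eq:P} holds with $R=k^{\Oh(1)}$ after scaling. The $(1,3)$ block of $C^{-1}C^{-\top}$ is $UV$.

If $\E(x,B)$ is $\gamma$-maximal, then $Y=CBC^\top$ has diagonal entries at most one and $\det Y\ge\gamma^2$. Hence $D(Y)\le2\log(1/\gamma)$ and $\|Y\|\le3k$. Lemma~\ref{lem:div} gives $\|Y-I\|_F^2\le12k\log(1/\gamma)$. For a suitable $\log(1/\gamma)=k^{-\Oh(1)}$, every entry of $B=C^{-1}YC^{-\top}$ is within $1/3$ of the corresponding entry of $C^{-1}C^{-\top}$. Rounding by binary search recovers $UV$.
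\end{proof}

\section{Conclusion}
Up to logarithmic factors, the maximum-volume inscribed ellipsoid of a polytope with $m$ facets costs no more than one product of $m\times m$ matrices, and no less than one product of $0$--$1$ matrices of comparable order. The same upper bound holds for the covering problem. The $\sqrt m$ Newton steps of earlier methods are replaced by polylogarithmically many long steps, each computed from one fixed linear system and sparse updates.

Three questions remain open: whether the dependence on $\log(R/\epsilon)$ can be made linear at this cost in $m$, what the best bound is when $m$ is much larger than $n^2$, and whether the flow has a numerically stable and practical implementation.

\end{document}
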